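\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\scB}{\mathscr{B}}
\newcommand{\scE}{\mathscr{E}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\scS}{\mathscr{S}}
\newcommand{\scX}{\mathscr{X}}
\newcommand{\scY}{\mathscr{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tY}{\widetilde{Y}}
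\newcommand{\rd}{\mathrm{d}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Stable Degeneration of Lagrangian Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a counterpart of Kaledin's conjecture for Lagrangian fibrations of possibly singular symplectic varieties. Over every point of the base there is exactly one divisor along which the symplectic form stays non-degenerate, and it is a Koll\'ar component. With no hypothesis on the fiber, it degenerates the fibration to a conical one with semi-log-canonical total space. The non-normality of the limit is governed by a lattice $\Lambda$ with an action of a finite group $W$, and the base of the limit is equidimensional over $\Lambda_\bC/W$. We also determine the growth of the special K\"ahler potential at every point, up to a logarithmic factor.
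\end{abstract}

\maketitle

\section{Introduction}

Kaledin's conjecture asserts that every symplectic singularity is a cone. It was proved by Xu and Zhuang \cite{XZ}, following a program of Namikawa and Odaka \cite{NO}. The main step is to find a divisor over the singularity along which the symplectic form does not degenerate. Odaka \cite{Oda} has since shown that the cone is hyperk\"ahler and quasi-regular.

These results give local models for birational contractions of symplectic varieties. By \cite{Mat99}, a projective hyperk\"ahler manifold has just one other kind of contraction to a positive dimensional base, namely a Lagrangian fibration. Its singular fibers are classified over general points of the discriminant \cite{Mat01,HO}. Over deeper points, conical models are known in examples, the best known being the degeneration of the Beauville--Mukai system to the Hitchin system \cite{DEL,dCMS}. Seiberg--Witten theory predicts a general picture: every point should have a scale invariant limit, possibly coupled to an infrared free gauge theory (see \cite{AD,CC}). In this paper we construct the limit at every point.

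Let $f\colon (Y,\omega)\to B$ be a Lagrangian fibration with $n=\dim B\ge 2$, and let $0\in B$. Over the smooth locus of $f$, contraction with $\omega$ is an isomorphism
\[
\sigma\colon T_B\longrightarrow F:=f_*\Omega^1_{Y/B}.
\]
The pullback of the Hodge metric by $\sigma$ is the special K\"ahler metric \cite{DM,Fre}. Along a prime divisor $E$ over $B$, we regard $\sigma$ as a map from the logarithmic tangent bundle to the canonical extension of $F$, and write $r(E)\in\bQ$ for its vanishing order. We call $E$ \emph{admissible} if the leading term of $\sigma$ is again an isomorphism (Definition \ref{def:admissible}).

\begin{thm}\label{thm:divisor}
There is a unique admissible divisor $D$ over $0\in B$. Put $r=r(D)$. Then:
\begin{enumerate}
\item $D$ is a Koll\'ar component of a klt pair $(B,\Theta)$. In particular, $\scB_0:=\Spec(\gr_D\cO_{B,0})$ is a normal cone of klt type.
\item $\ord_D(g)\ge r>0$ for all $g\in\fm_0$.
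\item Let $|x|_D=\max_i|g_i(x)|^{1/\ord_D(g_i)}$, where the $g_i\in\fm_0$ lift homogeneous generators of $\gr_D\cO_{B,0}$. Near $0$, the special K\"ahler metric has a potential $K$ with
\[
c\,|x|_D^{2r}\le K(x)\le C\,|x|_D^{2r}\log(1/|x|_D).
\]
\end{enumerate}
\end{thm}

Thus every point has canonical scaling dimensions $\ord_D(g_i)/r$, which are rational and at least one. The next theorem lifts the degeneration of the base to the total space. It is the analogue of \cite[Theorem 1.1]{XZ}.

\begin{thm}\label{thm:degeneration}
Let $m>0$ be sufficiently divisible, let $\ell=mr$, and let $\scB\to\bA^1_t$ be the test configuration of $B$ given by $m\cdot\ord_D$. Then $f\times\mathrm{id}_{\bG_m}$ extends to a $\bG_m$-equivariant projective morphism $\scY\to\scB$, with $\scY$ normal, such that:
\begin{enumerate}
\item $\scY_0$ is semi-log-canonical with trivial dualizing sheaf, all its components dominate $\scB_0$, and $f_0\colon\scY_0\to\scB_0$ satisfies $f_{0*}\cO_{\scY_0}=\cO_{\scB_0}$;
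\item $t^{-\ell}\omega$ specializes to a form $\omega_0$ of weight $\ell$, which is symplectic on the smooth locus of $\scY_0$ and vanishes on the general fiber of $f_0$.
\end{enumerate}
\end{thm}

A non-normal limit occurs already for the Kodaira fibers $I_\nu$ and $I_\nu^*$ with $\nu>0$. In general, let $k$ be the toric rank of the semistable reduction along $D$. The monodromy acts on the lattice $\Lambda\cong\bZ^k$ of this torus through a finite group $W$ (see Section \ref{s:toric}). Put $\ft=\Lambda\otimes\bC$. In the physical picture, $\ft$ and $W$ are the Cartan subalgebra and the Weyl group of the gauge group.

\begin{thm}\label{thm:toric}
There is a canonical equidimensional surjection $\chi\colon\scB_0\to\ft/W$, which is $\bG_m$-equivariant when linear functions on $\ft$ are given the weight of $\omega_0$. If $k=n$, then $\chi$ is an isomorphism.
\end{thm}

At the other extreme, the degeneration is equisingular.

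\begin{thm}\label{thm:trivial}
The variety $\scY_0$ has symplectic singularities if and only if $k=0$. In that case $\scY\to\bA^1$ is analytically locally trivial, and $f^{-1}(0)$ has the same integral cohomology as the fiber of $f_0$ over the vertex. If moreover $Y$ is smooth, then $\scY_0$ is smooth and $H^i(f^{-1}(0),\bQ)$ is pure of weight $i$ for all $i$.
\end{thm}

In contrast with Kaledin's conjecture, the fibration need not be isomorphic to its limit (Example \ref{ex:kodaira}). Two natural statements are not proved here. We do not show that $D$ minimizes a normalized volume, and for $0<k<n$ we do not identify $\chi^{-1}(0)$ as the base of a conical Lagrangian fibration. The recent theorems on the singularities of $B$ when $Y$ is a hyperk\"ahler manifold \cite{Ope,FC} are not used.

\subsection*{Sketch of proof}

Let $A(E)$ be the vanishing order of $\det\sigma$ along $E$. It is the log discrepancy given by the canonical bundle formula. We have $A(E)\ge n\,r(E)$, with equality exactly when $E$ is admissible. This is parallel to the non-degeneracy criterion of \cite[Section 3]{XZ}. There, equality is obtained from K-semistability. Here it comes from Hodge theory.

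Near $0$ the form $\sigma$ has a canonical primitive $z$, whose components are the special coordinates. Its indefinite Hodge norm is the potential $K$. On a suitable resolution, $z$ vanishes along the divisor $Z=\sum r(E)E$, the sum being taken over the components of the fiber over $0$. By the comparison principle, the set $\{K<s\}$ has volume at least $c\,s^n/|\log s|^n$. If no divisor were admissible, this volume would be $O(s^{n+\delta})$. This proves existence. The volume bound is an elementary relative of the non-collapsing estimates of \cite{GPSS}.

For uniqueness we show that $\log K$ is plurisubharmonic up to a $\log\log$ term, so that $-Z$ is nef. The admissible divisors then form a connected set, by the Koll\'ar--Shokurov theorem. A residue computation shows that two of them cannot meet. The same nefness shows that $D$ is a Koll\'ar component, and the minimal model program then produces $\scY$. Finally, $\chi$ is the leading term of the toric special coordinates.

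Section \ref{s:special} constructs $z$, and Section \ref{s:divisor} proves Theorem \ref{thm:divisor}. Sections \ref{s:total}, \ref{s:toric} and \ref{s:trivial} prove the other three theorems. Section \ref{s:examples} contains two examples.

\subsection*{Notation and Conventions}

Varieties are quasi-projective over $\bC$. A \emph{symplectic variety} is a klt variety with an algebraic closed non-degenerate reflexive $2$-form. A \emph{Lagrangian fibration} is a projective morphism $f\colon Y\to B$ from a symplectic variety such that $f_*\cO_Y=\cO_B$ and the general fiber is Lagrangian. We take $B$ affine. Reflexive forms on klt spaces extend to resolutions \cite{GKKP,KS}. The \emph{log order} of a form along a divisor $E$ is its order as a section of $\Omega^p(\log E)$, as in \cite[Section 3]{XZ}. Under a finite cover it is multiplied by the ramification index. We follow \cite{KM,Kol13} for birational geometry, and \cite[Section 2]{XZ} for Koll\'ar components and test configurations. In estimates, $c$ and $C$ denote positive constants.

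\section{Special coordinates near a singular fiber}\label{s:special}

\subsection{Charts}

The general fiber of $f$ is klt, and Hamiltonian vector fields trivialize its tangent sheaf. It is therefore smooth \cite[Theorem 6.1]{GKKP}, hence an abelian variety. Let $B^\circ\subseteq B$ be a smooth dense open set over which $f$ is smooth. Embed $Y$ in $\mathbb P^a\times\bC^b$, and let $\kappa$ be the restriction of the standard K\"ahler form. On $\cV=R^1f_*\bC\otimes\cO_{B^\circ}$ we have the Gauss--Manin connection $\nabla$ and the flat forms
\[
Q(u,v)=\int u\wedge v\wedge\kappa^{n-1},\qquad h(u,v)=iQ(u,\bar v).
\]
We write $h(u)=h(u,u)$. The decomposition $\cV=F\oplus\overline F$ is $h$-orthogonal, with $h>0$ on $F$ and $h<0$ on $\overline F$. The Hodge norm is denoted by $|\cdot|$. Since $\omega$ is closed, $\sigma$ is $\nabla$-closed as a $\cV$-valued $1$-form.

A \emph{good model} is a projective resolution $\pi\colon\tB\to B$ with an SNC divisor $\Sigma$ such that $\tB\setminus\Sigma$ is an open subset of $B^\circ$ and $G:=\pi^{-1}(0)_{\rm red}$ is a union of components of $\Sigma$. A \emph{chart} is a Kummer cover of a small polydisc in $\tB$, with coordinates $t_1,\dots,t_n$, center $o$ and boundary $\{t_1\cdots t_l=0\}$, on which the monodromy is unipotent. Charts are defined in the same way on any SNC pair whose interior maps to $B^\circ$. We shrink them without comment.

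We recall the theory of degenerations in weight one \cite{Sch}. On a chart, the canonical extension of $\cV$ is $V\otimes\cO$ for a vector space $V$, on which we fix a norm $\|\cdot\|$. It is compatible with pullback along maps of charts. In this frame $Q$ is constant, and with $y_j=-\log|t_j|^2$ we have
\begin{equation}\label{eq:frame}
\nabla=\rd+\sum_{j\le l}N_j\frac{\rd t_j}{t_j},\qquad N_iN_j=0,\qquad h=h_0+\sum_{j\le l}y_jq_j .
\end{equation}
Here $h_0$ is a constant Hermitian form for which the $N_j$ are self-adjoint. The form $q_j=-h_0(N_j\,\cdot,\cdot)$ is semipositive with kernel $\ker N_j$, so $q_j(u)$ is comparable to $\|N_ju\|^2$. By the nilpotent orbit theorem, $F$ extends to a subbundle, and $h_0+y_0\sum q_j$ is positive definite on $F_o$ for some constant $y_0$. Hence
\begin{equation}\label{eq:norm}
c\|u\|^2+\tfrac12\textstyle\sum_j y_jq_j(u)\le|u|^2\le C(1+\sum_j y_j)\|u\|^2\qquad(u\in F).
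\end{equation}
The forms $h_0$ and $q_j$ vanish on $\sum_i\operatorname{Im}N_i$, and $F_o$ is Lagrangian for $Q$. It follows that
\begin{equation}\label{eq:transverse}
F_o\cap\textstyle\sum_i\operatorname{Im}N_i=0\qquad\text{and}\qquad F_o+\ker N_j=V.
\end{equation}

\subsection{Orders of the symplectic form}

\begin{defn}\label{def:admissible}
Let $E$ be a prime divisor over $B$, realized as a component of $\Sigma$ on a good model. On a chart at a general point of $E$, view $\sigma$ as a meromorphic map $T(-\log)\to F$. Let $r(E)$ and $A(E)$ be the orders of $\sigma$ and $\det\sigma$, divided by the ramification index of the chart along $E$. Then $A(E)\ge n\,r(E)$, and $E$ is \emph{admissible} if equality holds.
\end{defn}

On a semistable model over the generic point of $E$, the canonical extensions of $F$ and $\det F$ are the direct images of the relative logarithmic $1$-forms and $n$-forms \cite{Ste}. Since $\det\sigma$ corresponds to $\omega^n$, we get
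\begin{equation}\label{eq:A}
A(E)=\min_{\scG}\frac{A_Y(\scG)}{\ord_\scG(E)},
\end{equation}
where $\scG$ runs over the divisors over $Y$ that dominate $E$. Let $M$ be the $\bQ$-line bundle on $\tB$ which is $\det F$ on charts. It is nef over $B$ \cite{Kaw}, and the divisor of $\det\sigma$ gives the canonical bundle formula
\begin{equation}\label{eq:cbf}
K_{\tB}+\sum_{E\subseteq\Sigma}(1-A(E))E+M\sim_\bQ0 .
\end{equation}

Let $\theta=i\sum h(\sigma(\partial_j),\sigma(\partial_{j'}))\,\rd t_j\wedge\rd\bar t_{j'}$ be the special K\"ahler form. As $\omega$ vanishes on the smooth fibers, $\theta$ is a constant multiple of the fiber integral $f_*(\omega\wedge\bar\omega\wedge\kappa^{n-1})$.

\begin{lem}\label{lem:regular}
On every chart, $\sigma$ is a holomorphic section of $F\otimes\Omega^1$. In particular $A(E)>0$ for all $E$. If $E$ lies over $0$, then $r(E)>0$.
\end{lem}

\begin{proof}
Let $\tY\to Y$ be a resolution, let $U$ be a chart, and let $X$ be a resolution of the main component of $\tY\times_BU$. The forms $\omega$ and $\kappa$ pull back to smooth forms on $X$, which is proper over $U$. So $\theta$ has locally finite mass on $U$. By \eqref{eq:norm}, the $\sigma(\partial_j)$ are square integrable, hence holomorphic. Thus $\sigma(t_j\partial_j)$ vanishes on $\{t_j=0\}$, which gives $A(E)>0$.

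Next we recall Matsushita's argument \cite{Mat00} that the fibers of $\tilde f\colon\tY\to B$ are isotropic. Since $Y$ has rational singularities and $K_Y\sim0$, the sheaf $R^2\tilde f_*\cO_{\tY}\cong R^2\tilde f_*\cO(K_{\tY})$ is torsion free \cite{Kol86}. The section defined by $\bar\omega$ vanishes generically, so it is zero. If a smooth projective variety $S$ maps to a fiber, then $\bar\omega$ has zero class in $H^2(S,\cO_S)$, and so $\omega$ pulls back to zero on $S$.

Now let $U$ be a chart at a general point of a divisor $\{t_1=0\}$ over $0$. Let $\kappa_0$ be the Euclidean form and $\psi$ a cutoff function on $U$. The integral of
\[
\psi\,\omega\wedge\bar\omega\wedge\kappa^{n-1}\wedge\kappa_0^{n-2}
\]
over the divisor $\{t_1=s\}\subseteq X$ is continuous in $s$, and it vanishes at $s=0$ by isotropy. For $s\ne0$ it is at least $c\sum_{j>1}\int_{t_1=s}\psi\|\sigma(\partial_j)\|^2$, by \eqref{eq:norm}. So $\sigma(\partial_j)$ vanishes on $\{t_1=0\}$ for $j>1$. The same holds for $\sigma(t_1\partial_1)$, and therefore $r(E)>0$.
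\end{proof}

For a reflexive $p$-form $\beta$ on $B$, let $\beta^\sharp=\beta\circ\wedge^p\sigma^{-1}$, a section of $\wedge^pF^*$.

\begin{lem}\label{lem:inverse}
The section $\beta^\sharp$ is holomorphic on every chart. Hence $\beta$ has log order at least $p\,r(E)$ along every $E$. Moreover, $A(E)\le1$ if $E$ is a divisor on $B$.
\end{lem}

\begin{proof}
The form $\omega$ turns $f^*\beta$ into a reflexive $p$-vector field $P$ on $Y$. It is tangent to the smooth fibers, and equals $\pm\beta^\sharp$ on them. By normality, its contractions with differentials of regular functions are regular, so $|P|_\kappa$ is locally bounded on $Y$. For a holomorphic $p$-form $u$ on a smooth fiber, the constant $|u(P)|^2$ is at most $C|u|_\kappa^2$ pointwise. The integral $\int|u|^2_\kappa\kappa^n$ depends only on the class of $\kappa$, and is a constant multiple of $|u|^2$. So $\beta^\sharp$ has locally bounded Hodge norm. By \eqref{eq:norm} it grows at most logarithmically in the frame, and is therefore holomorphic. For the last assertion, take for $\beta$ an $n$-form that does not vanish along $E$.
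\end{proof}

\subsection{The canonical primitive}

On a chart centered over $G$, let $J$ be the set of indices $j$ such that $\{t_j=0\}$ lies over $G$.

\begin{lem}\label{lem:z}
Over a neighborhood of $0$ there is a unique section $z$ of $\cV$ with $\nabla z=\sigma$ which, on each chart centered over $G$, is holomorphic and vanishes over $G$. On any sufficiently high good model, we can write on these charts
\[
z=t^Zz',\qquad t^Z=\prod_{j\in J}t_j^{c_j},\qquad z'(o)\ne0,
\]
where $t^Z$ is an equation for the pullback of $Z:=\sum_{E\subseteq G}r(E)E$.
\end{lem}

\begin{proof}
Suppose $1\in J$. The operator $L=t_1\partial_1+N_1$ is invertible on germs of $V$-valued functions divisible by $t_1$. Put $z=L^{-1}\sigma(t_1\partial_1)$. For each logarithmic coordinate field $X$, the function $\nabla_Xz-\sigma(X)$ is divisible by $t_1$, by Lemma \ref{lem:regular}. It is killed by $L$, because $\sigma$ is closed. Hence $\nabla z=\sigma$. For $j\in J$, the function $\sigma(t_1\partial_1)$ is divisible by $t_j$, and so is $z$. A flat holomorphic section is constant in the frame, which gives uniqueness. The local sections therefore glue near the compact set $G$.

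We claim that $z$ vanishes only over $G$. By Lemma \ref{lem:regular}, each $N_jz/t_j$ is holomorphic, and $\sigma=\rd z+\sum(N_jz/t_j)\,\rd t_j$. So $\sigma$ pulls back to zero on any curve germ through $o$ on which $z=0$. By Lemma \ref{lem:inverse}, all functions from $B$ are constant on that curve. This proves the claim.

For $q$ sufficiently divisible, the functions $g$ near $G$ with $|g|\le C\|z\|^q$ on charts form a coherent ideal. Indeed, it consists of the invariants in the integral closure of the $q$-th power of the ideal of $z$. It is cosupported on $G$, hence algebraic. It contains the $q$-th powers of the coordinates of $z$ in an eigenbasis for the deck group. On a good model where it is principal, $z$ is therefore a monomial times a nowhere vanishing section. Finally,
\begin{equation}\label{eq:radial}
\sigma(t_j\partial_j)=t^Z\big((c_j+N_j)z'+t_j\partial_jz'\big),
\end{equation}
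and $c_j+N_j$ is invertible for $j\in J$. So $c_j$ is the log order of $\sigma$ along $\{t_j=0\}$.
\end{proof}

From now on, all good models are as in Lemma \ref{lem:z}.

\section{The admissible divisor}\label{s:divisor}

\subsection{The special K\"ahler potential}

Put $K=h(z)$. Then $i\partial\bar\partial K=\theta$. On a chart centered over $G$, put $y=\max_{j\in J}y_j$.

\begin{prop}\label{prop:potential}
Near $G$ and outside $\Sigma$, we have
\begin{equation}\label{eq:K}
c\,|t^Z|^2\le K\le Cy\,|t^Z|^2,
\end{equation}
and $\Psi=\log K-C_1\log(-\log K)$ is plurisubharmonic for some $C_1\ge1$.
\end{prop}

\begin{proof}
Fix $j\in J$. By \eqref{eq:radial}, $e=(c_j+N_j)z'(o)$ is a nonzero vector of $F_o$, and $c_jz'(o)=e-N_je/c_j$. By \eqref{eq:frame},
\[
c_j^2\,\big(h_0+y_0\textstyle\sum_iq_i\big)(z'(o))=\big(h_0+y_0\sum_iq_i\big)(e)+2q_j(e)/c_j>0 .
\]
By continuity we obtain
\begin{equation}\label{eq:Klower}
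K\ge|t^Z|^2\big(c+\tfrac12y_jq_j(z')\big).
\end{equation}
For $i\notin J$, the function $N_iz'$ is divisible by $t_i$, so $y_iq_i(z')$ is bounded. This proves \eqref{eq:K}. In particular $-\log K$ is comparable to $y$.

Write $z=\xi+\zeta$ with $\xi\in F$ and $\zeta\in\overline F$. Then $K=|\xi|^2-|\zeta|^2$, and $|\zeta|$ is the norm of the functional $Q(z,\cdot)$ on $F$. Since $Q(F,F)=0$, equation \eqref{eq:radial} gives
\[
c_j\,Q(z,u)=-t^ZQ(N_jz'+t_j\partial_jz',u)\qquad(u\in F).
\]
The form $Q(N_j\,\cdot,\cdot)$ factors through $V/\ker N_j$ in both variables, so $|Q(N_jz',u)|^2\le Cq_j(z')q_j(u)$. By \eqref{eq:norm} and \eqref{eq:Klower},
\[
|\zeta|^2\le C|t^Z|^2\big(q_j(z')/y_j+|t_j|^2\big)\le CK/y_j^2 .
\]
This holds for every $j\in J$. With $w=\log K$, we conclude that $|\zeta|^2/K\le C_0/w^2$ near $G$, for some $C_0\ge1$.

For a tangent vector $X$ we have $\partial K(X)=h(\sigma(X),\xi)$. The Cauchy--Schwarz inequality gives $i\partial K\wedge\bar\partial K\le(K+|\zeta|^2)\,\theta$, and so
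\[
i\partial\bar\partial w\ge-\frac{|\zeta|^2}{K}\,i\partial w\wedge\bar\partial w\ge-\frac{C_0}{w^2}\,i\partial w\wedge\bar\partial w .
\]
Take $C_1=2C_0$. For $-w\ge C_1$, the function $w-C_1\log(-w)$ has first derivative in $[1,2]$ and second derivative $2C_0/w^2$. Hence $i\partial\bar\partial\Psi\ge0$.
\end{proof}

\begin{cor}\label{cor:nef}
The divisor $-Z$ is nef over $B$.
\end{cor}

\begin{proof}
By \eqref{eq:K}, the functions $\Psi-\log|t^Z|^2$ lie between $-C\log y$ and a constant. They extend across $\Sigma$, and are the local weights of a semipositive metric on $-Z$ near $G$ with zero Lelong numbers. All its multiples have trivial multiplier ideal, by Skoda's lemma. Fix a very ample divisor $H$. By Nadel vanishing \cite{Dem} and Castelnuovo--Mumford regularity, $K_{\tB}+(n+1)H-qZ$ is globally generated near $G$ for all divisible $q$. So $-Z$ is nef on $G$. The other fibers of $\pi$ do not meet $Z$.
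\end{proof}

\subsection{Existence and uniqueness}

\begin{prop}\label{prop:exists}
Some component of $G$ is admissible.
\end{prop}

\begin{proof}
The function $K$ extends to a continuous plurisubharmonic function on a neighborhood $U$ of $G$. Its Monge--Amp\`ere measure does not charge $\Sigma$ \cite{BT}, so it equals $\theta^n$. By \eqref{eq:K}, the set $\{K<s\}$ is relatively compact in $U$ for small $s$.

Let $\rho=\log\sum|g_i|^2$, where the $g_i$ generate $\fm_0$. After shrinking $U$, we have $\rho<0$ and $K\le e^{b\rho}$ for some $b>0$. Put
\[
R=b^{-1}\log(4/s),\qquad v=s+\frac{s}{2R}\max(\rho,-R).
\]
Then $s/2\le v\le s$, so $\{\rho\le-R\}\subseteq\{K<v\}\subseteq\{K<s\}$. The Monge--Amp\`ere mass of $\max(\rho,-R)$ on $\{\rho\le-R\}$ is bounded below by a fixed multiple of the multiplicity of $B$ at $0$, by the Lelong--Jensen formula. The comparison principle \cite{BT} gives
\begin{equation}\label{eq:volume}
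\int_{\{K<s\}}\theta^n\ge\int_{\{K<v\}}(i\partial\bar\partial v)^n\ge c\,\frac{s^n}{|\log s|^n}.
\end{equation}

On a chart, let $a_j\ge1$ be the log order of $\det\sigma$ along $\{t_j=0\}$. By \eqref{eq:norm},
\[
\theta^n\le C\Big(1+\sum y_j\Big)^n\prod_{j\le l}|t_j|^{2a_j-2}\,\rd V .
\]
If no component of $G$ is admissible, there is $\delta>0$ with $a_j\ge(n+2\delta)c_j$ for all $j\in J$. Then $K^{-n-\delta}$ is integrable for $\theta^n$, by \eqref{eq:K}. So $\{K<s\}$ has volume $O(s^{n+\delta})$, which contradicts \eqref{eq:volume}.
\end{proof}

\begin{prop}\label{prop:unique}
There is exactly one admissible divisor $D$ over $0$.
\end{prop}

\begin{proof}
Put
\[
\Gamma=\sum_{E\subseteq\Sigma}(1-A(E))E+nZ .
\]
Its coefficients are at most one, and those equal to one belong exactly to the admissible components of $G$. The divisor $\pi_*\Gamma$ is effective by Lemma \ref{lem:inverse}. By \eqref{eq:cbf} and Corollary \ref{cor:nef}, $-(K_{\tB}+\Gamma)\sim_\bQ M-nZ$ is nef over $B$. So the union of the admissible components is connected \cite[Theorem 5.48]{KM}.

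Suppose that two of them meet, and take a chart with boundary $\{t_1t_2=0\}$ at a general point of their intersection. The determinant of $\sigma/t^Z$ in the logarithmic frame has no zero in codimension one, so it is a unit. By \eqref{eq:radial}, the vectors $e_j=(c_j+N_j)z'(o)\in F_o$, for $j=1,2$, are then linearly independent. But
\[
c_2e_1-c_1e_2=(c_2N_1-c_1N_2)z'(o)
\]
is zero by \eqref{eq:transverse}. Hence each good model has exactly one admissible component over $0$. Any two divisors appear on a common good model.
\end{proof}

\subsection{The Koll\'ar component}

Let $r=r(D)$, so that $A(D)=nr$.

\begin{prop}\label{prop:kollar}
There is a projective birational morphism $B_D\to B$ with exceptional locus $D$ and with $-D$ ample. If $\varphi\colon\tB\to B_D$ is a good model dominating it, then $Z\ge r\varphi^*D$. Moreover, $D$ is a Koll\'ar component of a klt pair $(B,\Theta)$.
\end{prop}

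\begin{proof}
For small rational $\varepsilon>0$, the pair $(\tB,\Gamma-\varepsilon Z)$ is sub-klt, and $M-(n-\varepsilon)Z$ is nef and big over $B$. Add a suitable effective member of this class and push forward. We obtain a klt pair on $B$ for which $D$ has log discrepancy at most $\varepsilon r<1$. So $B_D$ exists, by \cite[Corollary 1.4.3]{BCHM} and passage to the ample model of $-D$. The divisor $Z-r\varphi^*D$ is $\varphi$-exceptional and $\varphi$-antinef. It is effective by the negativity lemma.

Put $\Gamma_D=\sum(1-A(E))E+nr\varphi^*D\le\Gamma$. The only coefficient of $\Gamma_D$ equal to one is that of $D$. The class $M-\varepsilon\varphi^*D$ is the sum of an ample class and an arbitrarily small effective $\varphi$-exceptional divisor. So it has an effective member $\Theta_1$ such that $(\tB,\Gamma_D+\Theta_1)$ is sub-plt. Since
\[
K_{\tB}+\Gamma_D+\Theta_1\sim_\bQ(nr-\varepsilon)\varphi^*D,
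\]
we may take $\Theta=\pi_*(\Gamma_D+\Theta_1)$.
\end{proof}

Write $d(E)$ for the coefficient of $E$ in $\varphi^*D$.

\begin{lem}\label{lem:gradient}
Let $g\in\fm_0$ and $j=\ord_D(g)$. Then $j\ge r$, and $(\rd g)^\sharp$ has order at least $(j-r)\,d(E)$ along every $E$. Moreover, $r(E)=r\,d(E)$ for every $E$ over $0$.
\end{lem}

\begin{proof}
The log order of $\rd g$ along a divisor $E$ over $0$ is $\ord_E(g)$. So $j\ge r$ by Lemma \ref{lem:inverse}. Let $x$ be a local equation of a Cartier multiple $qD$ on $B_D$. The Hodge metric on $F$ is Griffiths semipositive, so
\[
\log|(\rd g)^\sharp|-\frac{j-r}{q}\log|x|
\]
is plurisubharmonic over $B^\circ$. It is bounded above near the general point of each divisor of $B_D$. For $D$ this follows from admissibility and \eqref{eq:norm}, and for the others from Lemma \ref{lem:inverse}. Since $B_D$ is normal, it is locally bounded above everywhere. By \eqref{eq:norm}, this gives the bound on the order of $(\rd g)^\sharp$.

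Given $E$ over $0$, take $j$ divisible and choose $g$ generating $\cO(-jD)$ at the generic point of the center of $E$. Then $j\,d(E)=\ord_E(g)\ge r(E)+(j-r)\,d(E)$. So $r(E)\le r\,d(E)$. The opposite inequality is in Proposition \ref{prop:kollar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:divisor}]
Existence, uniqueness and (1) follow from Propositions \ref{prop:unique} and \ref{prop:kollar}. For the properties of $\scB_0$, see \cite{LX}. Part (2) follows from Lemmas \ref{lem:regular} and \ref{lem:gradient}. Part (3) follows from \eqref{eq:K}, since $Z=r\varphi^*D$ and $|x|_D$ is comparable to the modulus of a local equation of $\varphi^*D$.
\end{proof}

\section{Degeneration of the total space}\label{s:total}

Choose $m$ such that $\ell=mr$ is an integer, and let
\[
\scB=\Spec\bigoplus_{j\in\bZ}t^{-j}\{g\in\cO(B)\mid m\ord_D(g)\ge j\}.
\]
It is normal, with central fiber $\scB_0$. Replacing $m$ by a multiple amounts to taking a root of $t$. We may assume that the monodromy around $\scB_0$ is unipotent.

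Let $\scE$ be a divisor over $\scB$, or over $Y\times\bG_m$, with center in $\scB_0$. Its restriction to $\bC(B)$ is $e\cdot\ord_E$ for a divisor $E$ over $0$. Put $s=\ord_\scE(t)>0$. The functions $g/t^{m\ord_D(g)}$ are regular on $\scB$. Choosing $g$ as at the end of the proof of Lemma \ref{lem:gradient}, we find
\begin{equation}\label{eq:center}
e\,d(E)\ge ms,\qquad\text{and hence}\qquad e\,r(E)\ge\ell s .
\end{equation}
Consider the form $\Omega=t^{-n\ell}\,\omega^n\wedge\rd t/t$ on $Y\times\bG_m$.

\begin{lem}\label{lem:order}
Let $\scG$ be a $\bG_m$-invariant divisor over $Y\times\bG_m$ with center in $\scB_0$. The log order of $\Omega$ along $\scG$ is non-negative. It is zero for some $\scG$, and every such $\scG$ dominates $\scB_0$.
\end{lem}

\begin{proof}
By \cite[Section 4]{BHJ}, $\ord_\scG$ is the Gauss extension of a divisorial valuation $u$ on $Y$, and the log order of $\omega^n\wedge\rd t/t$ is $A_Y(u)$. By \eqref{eq:A} and \eqref{eq:center},
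\[
A_Y(u)\ge eA(E)\ge ne\,r(E)\ge n\ell s .
\]
Equality forces $E=D$ and $e=ms$, which means that $\scG$ dominates $\scB_0$. Conversely, a divisor computing the minimum in \eqref{eq:A} for $D$ has a Gauss extension for which equality holds.
\end{proof}

\begin{prop}\label{prop:model}
After replacing $m$ by a multiple, there is a normal equivariant projective extension $\scY\to\scB$ of $f\times\mathrm{id}$ such that $\scY_0=\dv(t)$ is reduced and $\Omega$ generates $\cO(K_\scY+\scY_0)$. The pair $(\scY,\scY_0)$ is log canonical, and all its log canonical centers dominate $\scB_0$.
\end{prop}

\begin{proof}
Take a resolution $\tY\to Y$ which is an isomorphism over $B^\circ$. Extend $\tY\times\bG_m$ to a smooth equivariant variety $\scX$, projective over $\scB$, whose reduced central fiber $X_0$ is SNC. By Lemma \ref{lem:order}, $\Omega$ is a section of $K_\scX+X_0$. Let $P\ge0$ be its divisor.

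Then $\Omega$ has non-negative log order along every divisor over $\scX$. If the log order is zero, the center is a stratum of $X_0$ that is not contained in $P$. By Lemma \ref{lem:order}, applied to their blowups, all such strata dominate $\scB_0$, and at least one exists. In particular, some component of $X_0$ dominates $\scB_0$ and is not contained in $P$. Over $t\ne0$, the divisor $P$ is exceptional over $Y\times\bG_m$. Thus $P$ is vertical, and every prime divisor of $\scB$ is dominated by a divisor outside $P$. In other words, $P$ is very exceptional over $\scB$.

By \cite[Theorem 1.8]{Bir}, a $(K_\scX+X_0)$-MMP with scaling over $\scB$ terminates with a $\bQ$-factorial dlt model $(\scX',X_0')$, and contracts exactly the components of $P$. It is equivariant because $\bG_m$ is connected. Let $H$ be a general very ample divisor on $Y$, and let $H'$ be the transform of $H\times\bG_m$ on $\scX'$. For $0<\varepsilon\ll\delta\ll1$, the pair
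\[
(\scX',\,X_0'-\delta\dv(t)+\varepsilon H')
\]
is klt, and its log canonical divisor is $\bQ$-linearly equivalent to $\varepsilon H'$. Its canonical model $\scY$ over $\scB$ exists by \cite{BCHM}. It is equivariant, and equals $Y\times\bG_m$ over $t\ne0$.

Since $\scX'\dashrightarrow\scY$ is a birational contraction, $\Omega$ generates $\cO(K_\scY+(\scY_0)_{\rm red})$. This property is preserved by taking a root of $t$ and normalizing, and a suitable root makes $\scY_0$ reduced. The log discrepancies of $(\scY,\scY_0)$ are the log orders of $\Omega$, which proves the remaining assertions.
\end{proof}

The map $\sigma$ does not see the component of $\omega$ in $f^*\Omega_B^2$. We control that component with Lemma \ref{lem:inverse}.

\begin{prop}\label{prop:form}
The log order of $\omega$ along every component of $\scY_0$ is at least $\ell$.
\end{prop}

\begin{proof}
We may take a further root of $t$, and so assume that there is a semistable model $p\colon\scS\to S$ over a neighborhood $S$ of the generic point of $\scB_0$. Logarithmic forms pull back to logarithmic forms. It therefore suffices to show that $t^{-\ell}\omega$ is a section of $\Omega^2_\scS(\log\scS_0)$.

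Suppose not, and let $j>0$ be minimal such that $\omega_1=t^{j-\ell}\omega$ is a section. The form $\omega_1$ vanishes on the fibers of $p$. Its image in $\Omega^1_S(\log S_0)\otimes F$ is $t^{j-\ell}\sigma$, which is divisible by $t$. So along $\scS_0$, the form $\omega_1$ is a nonzero section of $p^*\Omega^2_S(\log S_0)$. The fibers of $p$ are reduced and connected. After shrinking $S$, we can therefore write
\[
\omega_1=p^*\beta_1+t\,\omega_2
\]
with logarithmic forms $\beta_1$ and $\omega_2$, where $\beta_1$ is not divisible by $t$.

Let $T\subseteq\tY$ be a general complete intersection of dimension $n$. The trace of $\omega|_T$, divided by $\deg(T/B)$, is a reflexive $2$-form $\beta$ on $B$. Restrict the identity above to the normalized base change of $T$, and take the normalized trace. Traces preserve logarithmic forms, so $t^{j-\ell}\beta\equiv\beta_1$ modulo $t$. But $\beta$ has log order at least $2\ell$ along $S_0$, by Lemma \ref{lem:inverse}. So $t$ divides $\beta_1$, a contradiction.
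\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degeneration}]
Take $\scY$ as in Proposition \ref{prop:model}. It is klt, hence Cohen--Macaulay. By adjunction, $\scY_0$ is semi-log-canonical, and its dualizing sheaf is generated by the residue of $\Omega$. The map $f_0$ has connected fibers, and every component of the reduced scheme $\scY_0$ dominates the normal variety $\scB_0$. So $f_{0*}\cO_{\scY_0}=\cO_{\scB_0}$.

By Proposition \ref{prop:form}, $t^{-\ell}\omega$ is a regular relative form on the smooth locus of $\scY\to\bA^1$. It is closed, has weight $\ell$, and vanishes on the fibers over $\scB$ wherever they are smooth. Its restriction $\omega_0$ has the same properties. It is non-degenerate because $\omega_0^n$ is the residue of $\Omega$.
\end{proof}

\section{The toric part}\label{s:toric}

Let $N$ be the residue of $\nabla$ along $\scB_0$. Its rank is the toric rank $k$. Consider a punctured tubular neighborhood of a dense open subset of $\scB_0$. The loop around $\scB_0$ is central in its fundamental group, so $\ker N$ is a local subsystem of $R^1f_*\bC$ there. The quotient $\ft=V/\ker N$ extends across $\scB_0$. It carries a lattice $\Lambda$ and the positive definite form induced by $N$, so its monodromy group $W$ is finite. Let $B'\to\scB_0$ be the corresponding normal Galois cover.

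We use charts on resolutions of $\scB$ that map to $\tB$. By \eqref{eq:center}, the section $t^{-\ell}z$ is holomorphic on those centered over $\scB_0$. Its image in $\ft$ restricts to a $W$-equivariant holomorphic map
\[
a=(a_1,\dots,a_k)\colon B'\to\ft .
\]
It is homogeneous of weight $\ell$, hence algebraic. Let $\chi\colon\scB_0\to\ft/W$ be the induced map.

Any prime divisor $P$ over $\scB_0$ can be realized as the intersection of the strict transform of $\scB_0$ with another boundary component $\scE$ of such a resolution. Restrict $t^{-\ell}\sigma$ to logarithmic vector fields that kill $t$, and then to the strict transform. On a chart at a general point of $P$, we obtain a holomorphic map
\[
\sigma_0\colon T(-\log P)\to F .
\]
It is generically an isomorphism, since $D$ is admissible. Let $A_0(P)$ be the normalized order of $\det\sigma_0$. As in \eqref{eq:A}, it is the least normalized log order of $\Omega$ along a divisor dominating $\scE$. Hence $A_0(P)>0$, by Proposition \ref{prop:model}. For a divisor $P'$ over $B'$ lying over $P$ with ramification index $e$, put $A'(P')=eA_0(P)$.

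\begin{lem}\label{lem:toric}
\begin{enumerate}
\item $A'(P')\ge\sum_{i=1}^k\ord_{P'}(a_i)$ for every divisor $P'$ over $B'$.
\item $A'(P')\le1$ for every prime divisor $P'$ on $B'$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:transverse}, the map $F\to\ft$ is surjective. Its composition with $\sigma_0$ is $\rd a$, because the residues of $\nabla$ take values in $\ker N$. So in a suitable frame, $k$ rows of $\sigma_0$ are $\rd a_1,\dots,\rd a_k$. In the logarithmic frame at a general point of $P$, each $\rd a_i$ is divisible by $a_i$. This proves (1).

Let $g\in\fm_0$ have order $j$ along $D$. The relative differential of $g/t^{mj}$, composed with $(t^{-\ell}\sigma)^{-1}$, equals $t^{\ell-mj}(\rd g)^\sharp$. It is holomorphic on charts, by Lemma \ref{lem:gradient} and \eqref{eq:center}. The functions $g/t^{mj}$ generate $\cO(\scB_0)$. Hence $\rd u\in\sigma_0^*(F^*)$ for every function $u$ on $\scB_0$.

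Now let $P$ be a divisor on $\scB_0$. Apply this to local coordinates $u_1,\dots,u_n$ with $P=\{u_n=0\}$. Their Jacobian has log order one, so $A_0(P)\le1$. The forms $\rd u_1,\dots,\rd u_{n-1}$ are part of a logarithmic frame, so $\sigma_0$ has corank at most one along $P$.

Let $\tau$ be the deck transformation of the chart given by a loop around $P$. It preserves $\sigma_0$ and acts trivially on the logarithmic tangent spaces along $P$. So it fixes a hyperplane in the fiber of $F$ pointwise, and its determinant there is $\exp(\pm2\pi iA_0(P))$. On the quotient $\ft$ it acts by an element of $W$, which is real. If that element is nontrivial, it is therefore a reflection of order two, and $A_0(P)=1/2$. In both cases $eA_0(P)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
On a high resolution $\tB'\to B'$, the divisor of $\det\sigma_0$ gives
\[
K_{\tB'}+\sum(1-A'(P'))P'+M'\sim_\bQ0,
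\]
where $M'$ is the pullback of $M$, and is nef and big over $B'$. Add the pullback of $(1-\varepsilon)\sum\dv(a_i)$. By Lemma \ref{lem:toric}(1) and the positivity of $A'$, the resulting pair is sub-klt. Replace $M'$ by a suitable effective divisor and push forward. By Lemma \ref{lem:toric}(2), we obtain $\Theta'\ge0$ such that
\[
\big(B',\,\Theta'+(1-\varepsilon)\textstyle\sum_i\dv(a_i)\big)
\]
is klt.

In a $\bQ$-factorial log canonical pair, the coefficients of the boundary divisors through a point of codimension $q$ add up to at most $q$ \cite[Theorem 18.22]{Kol92}. Apply this on a small $\bQ$-factorialization of $B'$, and let $\varepsilon\to0$. We find that every component of $a^{-1}(0)$ has codimension at least $k$. The $\bG_m$-action contracts $B'$ to its vertex, so all fibers of $a$ have dimension $n-k$. Thus $a$ is open. Its image is a cone containing $0$, so it is surjective. The same then holds for $\chi$.

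If $k=n$, then $a$ is finite and $\det\sigma_0=\rd a_1\wedge\dots\wedge\rd a_n$. By Lemma \ref{lem:toric}(2), this form vanishes on no divisor of $B'$. So $a$ is \'etale by purity of the branch locus, and is an isomorphism. Hence $\scB_0=\ft/W$.
\end{proof}

\section{Local triviality}\label{s:trivial}

We need a Poincar\'e lemma. The argument is the one Kaledin used for symplectic forms \cite[Corollary 2.8]{Kal}.

\begin{lem}\label{lem:poincare}
On the analytic germ of a klt variety, every closed reflexive form of degree one or two is the differential of a reflexive form.
\end{lem}

\begin{proof}
Let $X$ be a resolution of a contractible Stein neighborhood, which retracts onto its SNC central fiber $X_0$. The form extends to $X$, and $H^i(X,\cO_X)=0$ for $i>0$. By the exponential sequence, $H^1(X,\bZ)=0$, which settles degree one. The same sequence shows that $H^2(X_0,\bQ)$ is spanned by Chern classes. It is therefore pure of type $(1,1)$, and injects into the cohomology of the components of $X_0$. So a closed holomorphic $2$-form has zero class in $H^2(X,\bC)$. Since $H^1(X,\cO_X)=0$, it has a holomorphic primitive.
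\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trivial}]
Suppose $k=0$. The generic fiber then has good reduction, \'etale locally at the generic point of $\scB_0$. On the smooth model, $\Omega$ has log order zero only along the central fiber. By Proposition \ref{prop:model}, the pair $(\scY,\scY_0)$ is plt with irreducible boundary. So $\scY_0$ is klt, hence symplectic. Conversely, if $\scY_0$ is symplectic, then $f_0$ is generically smooth, and $N=0$.

Assume $k=0$. As in \cite[Section 4]{XZ}, we lift the vector field $\partial_t$. We work on the analytic germ of $\scY$ at a point of $\scY_0$. By Proposition \ref{prop:form}, $\omega$ is a closed reflexive form on $\scY$. So $\omega=\rd\gamma$, by Lemma \ref{lem:poincare}. We claim that $\gamma$ can be chosen divisible by $t^\ell$.

The pullback of $\gamma$ to $\scY_0$ is closed, hence exact. After subtracting an exact form, $\gamma$ has log order at least one along $\scY_0$. Suppose that its log order is at least $j$, where $1\le j\le\ell$. The residue of $t^{-j}\gamma$ is a holomorphic function on the normal space $\scY_0$. Extend it to a function $g$, and subtract $\rd(t^jg)/j$ from $\gamma$. Then $\gamma=t^j\gamma'$ with $\gamma'$ reflexive, and
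\begin{equation}\label{eq:gamma}
t^{-j}\omega=\rd\gamma'+j\,\frac{\rd t}{t}\wedge\gamma' .
\end{equation}
If $j<\ell$, the left side has zero residue. So $\gamma'$ pulls back to zero on $\scY_0$, and $\gamma$ has log order at least $j+1$. The claim follows by induction.

Now write $\gamma=t^\ell\gamma'$. Let $\eta$ be the vector field that kills $t$ and satisfies $\iota_\eta(t^{-\ell}\omega)=\gamma'$ as relative forms. It is holomorphic by normality. Let $\xi=t\partial_t$ be the generator of the $\bG_m$-action, so that $\iota_\xi\omega=0$. Contracting \eqref{eq:gamma} with $\xi$ gives $\iota_\xi\omega_0+\ell\gamma'=0$ on $\scY_0$. Hence $\xi+\ell\eta$ vanishes along $\scY_0$. So $(\xi+\ell\eta)/t$ is a holomorphic vector field that takes the value $1$ on $t$. Its flow trivializes the germ. In particular, $\scY_0$ is smooth if $Y$ is.

Let $\Phi=f^{-1}(0)$, and let $\Phi_0$ be the fiber of $f_0$ over the vertex. By local triviality, the nearby cycles of $\bZ_\scY$ are $\bZ_{\scY_0}$. By proper base change, $H^*(\Phi_0,\bZ)$ is the cohomology of the preimage of the Milnor fiber of $t\colon\scB\to\bA^1$ at the vertex. This Milnor fiber is the neighborhood $\{|x|_D<\varepsilon|t|^m\}$ of $0\in B$, and its preimage retracts onto $\Phi$. So the specialization map $H^*(\Phi_0,\bZ)\to H^*(\Phi,\bZ)$ is an isomorphism. It is a morphism of mixed Hodge structures.

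Finally, $H^i(\Phi_0)=H^i(\scY_0)$, because $f_0$ is proper and $\bG_m$ contracts $\scB_0$. If $\scY_0$ is smooth, this group has weights both at most $i$ and at least $i$.
\end{proof}

\section{Examples}\label{s:examples}

\begin{expl}\label{ex:kodaira}
For an elliptic fibration over a disc, $1/r$ equals
\[
1,\ \tfrac65,\ \tfrac43,\ \tfrac32,\ 2,\ 3,\ 4,\ 6\qquad\text{for the types}\qquad I_\nu,\ II,\ III,\ IV,\ I_\nu^*,\ IV^*,\ III^*,\ II^* .
\]
For a product of such fibrations, $D$ is the weighted blowup with these weights. The toric rank is the number of factors of type $I_\nu$ or $I_\nu^*$ with $\nu>0$, and each such $I_\nu^*$ contributes a reflection to $W$. These factors show that the logarithm in Theorem \ref{thm:divisor}(3) is needed. The family $y^2=x^3+ux+u$ has type $II$ and non-constant $j$-invariant. So even when $k=0$, a fibration need not be isomorphic to its limit.
\end{expl}

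\begin{expl}
Suppose that the test configuration of a divisor $E$ over $0$ lifts to a family of Lagrangian fibrations, with relative symplectic form $t^{-\ell}\omega$. Then $t^{-\ell}\sigma$ is an isomorphism at the generic point of the central fiber. So $E$ is admissible, and $E=D$. This applies to the degeneration of \cite{DEL} at the point $dC$ of the linear system $|dC|$ on a K3 surface, where $C$ is a smooth curve of genus at least two. There $\scB_0$ is the Hitchin base $\bigoplus_{i=1}^dH^0(C,K_C^i)$, with scaling dimensions $1,\dots,d$.
\end{expl}

\end{document}
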